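\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathsf e}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Exact solution and Tracy--Widom fluctuations of the true self-avoiding walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We let T\'oth's ``true'' self-avoiding walk, the lattice model behind the true self-repelling motion, make $N$ trips from a source to a target across $M$ sites, keeping its local times from one trip to the next. We show that this model is exactly solvable: in the stationary case, the law of the local time is given by an explicit determinant. We deduce that for every strength of the repulsion, and also when the initial local times vanish, the local time has fluctuations of order $M^{1/3}$ with the GUE Tracy--Widom law when $N$ is proportional to $M$.
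\end{abstract}

\section{Introduction}

The true self-avoiding walk with bond repulsion is the nearest-neighbour walk on $\Z$ that crosses an adjacent edge with probability proportional to $e^{-\beta \ell}$, where $\beta>0$ is fixed and $\ell$ is the number of earlier crossings of this edge. T\'oth \cite{Toth} introduced it as a variant of a model of Amit, Parisi and Peliti \cite{APP}. After $n$ steps, its displacement is of order $n^{2/3}$ and its local times are of order $n^{1/3}$. Its scaling limit is the true self-repelling motion (TSRM) of T\'oth and Werner \cite{TothWerner}, as was proved by Kosygina and Peterson \cite{KP}.

These exponents are also those of the Kardar--Parisi--Zhang (KPZ) class, and the Airy function governs the marginals \cite{DT} and the tails \cite{Dumaz} of the TSRM. What the TSRM has in common with KPZ models is the question that motivates \cite{Dumaz}. To our knowledge the resemblance has remained an analogy. The marginals of the TSRM are not Tracy--Widom laws, and the two universality classes are regarded as distinct (see for instance \cite{Maggs}). We show here that there is an exact relation: the local time profile of the walk is a solvable growth model with KPZ fluctuations, in which each passage of the walk lays down one layer.

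Here is a summary of the results. Start the walk from a source, with zero local times. Each time it reaches a target at distance $M+1$, put it back at the source without erasing the local times. Equivalently, release walkers one after the other on a common trail. Let $R_{N,M}$ be the number of times that the walk steps back onto the source during the first $N$ trips. We prove in Theorem \ref{thm:flat} that for every $\beta>0$, if $M\to\infty$ and $N/M\to\tau\in(0,\infty)$, then
$$
\PP\left(\frac{R_{N,M}-M\mu(N/M)}{\sigma(\tau)M^{1/3}}\le y\right)\longrightarrow F_2(y).
$$
Here $F_2$ is the GUE Tracy--Widom distribution function \cite{TW}, the constant $\sigma(\tau)>0$ is explicit, and
$$
\mu(\tau)=\min_{w>1}\left\{\frac{w\Theta'(w)}{\Theta(w)}+\frac{\tau}{w-1}\right\},\qquad \Theta(w)=\sum_{k\in\Z}e^{-\beta k^2}w^k .
$$
This comes from a determinantal formula, valid for all $\beta$, $N$ and $M$ when the initial local times are stationary (Theorem \ref{thm:exact}). Our results concern the local time at one edge. We do not obtain the joint law along the profile, and the method uses the exponential form of the weights.

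There is a simple reason to expect random matrices. When the stationary TSRM first hits a point, its profile between this point and the origin is a Brownian motion reflected on the initial profile \cite[Lemma 2.1]{Dumaz}. Each further trip should reflect a new Brownian motion on the previous one, and such a stack produces the largest eigenvalue of a GUE matrix \cite{Bary,GTW,Warren}. This picture gives the right answer when $N$ is fixed (Proposition \ref{prop:GUE}). It no longer applies when $N$ is comparable to $M$, because consecutive profiles are then at distance of order one and the lattice dynamics matters.

Two earlier lines of work are close to ours. Essler and Krauth \cite{EK} studied by Bethe ansatz the lifted TASEP, whose pointer can move like a zero-temperature version of the walk \cite{METK}. Pineau, Br\'emont, B\'enichou and Voituriez \cite{PBBV} considered several walkers on a common trail. They found exact splitting probabilities for saturating interactions, and studied those of the true self-avoiding walk numerically.

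Our starting point is a family of polynomial martingales attached to each site. From there on we use ideas of integrable probability: the nested contour integrals of \cite{BC,BCS}, an induction on a local relation as in \cite{BK}, and a comparison with a Schur measure as in \cite{Bor18}. Our moment formula has the same shape as those for higher spin vertex models \cite{CP}, but with $q>1$, and it is proved directly.

Section \ref{S2} sets up the notation. The exact formula is proved in Section \ref{S3} and analysed in Section \ref{S4}. Section \ref{S5} transfers the limit theorem to the flat initial condition.

\section{Preliminaries and notations}\label{S2}

Throughout, $\beta>0$ is fixed and
$$q:=e^{2\beta},\qquad p:=1/q,\qquad I:=(p^{1/2},q^{1/2}).$$

\subsection{Trips and local times}

The walk lives on $\{0,\dots,M+1\}$, with source $M+1$ and target $0$. (Excursions beyond the source would not touch the edges that we look at, so we suppress them.) We call $\{j,j+1\}$ the edge $j$. We are given integers $r_0(0),\dots,r_0(M)$, the \emph{initial profile}. The local time $\ell(j)$ is $2r_0(j)$ plus the number of crossings of the edge $j$ so far.

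From $j\in\{1,\dots,M\}$, the walk steps to $j+1$ or $j-1$ with probabilities proportional to $e^{-\beta\ell(j)}$ and $e^{-\beta\ell(j-1)}$. From $M+1$ it steps to $M$. When it reaches $0$, a \emph{trip} ends and the walk is put back at $M+1$. Define
$$r_i(j):=r_0(j)+\#\{\text{steps from $j$ to $j+1$ during the first $i$ trips}\}.$$
Thus $\ell(j)=2r_i(j)+i$ at the end of trip $i$, $r_i(0)=r_0(0)$, and $R_{N,M}=r_N(M)-r_0(M)$.

It will help to allow a bias: during trip $i$, the odds of a step to the right are multiplied by a number $a_i\in I$. The original walk has $a_i=1$. Suppose that the walk is at $j$ during trip $i$, and let $L$ and $r$ be the current values of the counts $r_\cdot(j)$ and $r_\cdot(j-1)$. Then $\ell(j)=2L+i$ and $\ell(j-1)=2r+i-1$, so the odds of a right step against a left step are
\begin{equation}\label{odds}
a_i\,p^{L-r+1/2}:1 .
\end{equation}
Every trip ends almost surely. Otherwise, at the smallest site visited infinitely often, the probability of a left step would tend to one.

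The next lemma is T\'oth's Ray--Knight description \cite{Toth}, adapted to several trips. Let $\mathcal F_{i,j}$ be generated by the $r_{i'}(j')$ with $i'<i$ or $j'<j$.

\begin{lemma}\label{lem:urn}
For $i,j\ge1$, the conditional law of $r_i(j)$ given $\mathcal F_{i,j}$ is as follows. Start a pair $(L,r)$ from $(r_{i-1}(j),r_{i-1}(j-1))$. At each stage increase either $L$ or $r$ by one, with the odds \eqref{odds}. Stop when $r$ reaches $r_i(j-1)+1$, and return $L$.
\end{lemma}

\begin{proof}
Attach to each $(i,j)$ an independent sequence of uniform variables, used for the successive decisions at $j$ during trip $i$. A right step increases $L$. Every left step but the last is followed by a return from $j-1$ to $j$, which increases $r$, and there are $r_i(j-1)-r_{i-1}(j-1)$ such returns. Hence $r_i(j)$ is the output of the procedure. By induction, it is a function of the initial profile and of the sequences attached to the $(i',j')$ with $i'\le i$ and $j'\le j$. So the sequence attached to $(i,j)$ is independent of $\mathcal F_{i,j}$.
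\end{proof}

In particular the law of $r_i(j)$ does not depend on $M\ge j$, and results on $r_N(M)$ apply to every edge.

\subsection{Versions of the initial profile}

The initial profile is \emph{flat} if $r_0\equiv0$. For $b\in I$, it is \emph{$b$-stationary} if $r_0(0)=0$ and its increments are independent with the discrete Gaussian law
$$\pi_b(k):=\frac{p^{k^2/2}\,b^k}{\Theta(b)},\qquad \Theta(w)=\sum_{k\in\Z}p^{k^2/2}w^k .$$
The case $b=1$ is the lattice counterpart of the stationary TSRM. We often write $a_0$ for $b$.

\subsection{Classical identities}

Write $(y;q)_m=\prod_{l=0}^{m-1}(1-yq^l)$, and similarly in base $p$, where $m=\infty$ is allowed. The Gaussian binomial is $\qb nm=(q;q)_n/((q;q)_m(q;q)_{n-m})$, and it is zero unless $0\le m\le n$. The function
$$\ee(y):=1/(-y;p)_\infty$$
decreases from $1$ to $0$ on $[0,\infty)$. We use the identities of Euler, Jacobi and $q$-Vandermonde \cite[Chapter 1]{GR}:
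\begin{gather}
\ee(y)=\sum_{k\ge0}\frac{(-y)^k}{(p;p)_k}\quad(|y|<1),\qquad (-y;p)_\infty=\sum_{k\ge0}\frac{p^{k(k-1)/2}y^k}{(p;p)_k},\label{euler}\\
\Theta(w)=(p;p)_\infty\,(-p^{1/2}w;p)_\infty\,(-p^{1/2}/w;p)_\infty,\label{jacobi}\\
\sum_{m=0}^n\qb nm(-t)^mq^{m(m-1)/2}\frac{(y;q)_m}{(yt;q)_m}=\frac{(t;q)_n}{(yt;q)_n}.\label{vand}
\end{gather}
The last one is an identity between rational functions, so it holds for $q>1$.

For $k\ge1$ and $1\le s\le k$, let $\mathcal C_s$ be the positively oriented circle with diameter $[p^{k+1-s},q^{2(k+1-s)}]$. It lies in the right half-plane and surrounds $I$, as well as $\mathcal C_t$ and $q\mathcal C_t$ for $t>s$. Put
$$\langle\Psi\rangle:=\frac1{(2\pi\ii)^k}\oint_{\mathcal C_1}\!\cdots\oint_{\mathcal C_k}\ \prod_{s<t}\frac{w_s-w_t}{w_s-qw_t}\ \Psi(w_1,\dots,w_k)\,dw_k\cdots dw_1 .$$
The following is \cite[Proposition 3.2.1]{BC} (see also \cite[Section 3]{BCS}) in base $p$, written in the variables $1/w_s$ and specialized to simple poles.

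\begin{propo}\label{prop:unnest}
Let $F$ be a rational function whose only poles in the right half-plane are simple poles at distinct points $a_0,\dots,a_N\in I$. Then
$$\frac1{(p;p)_k}\Big\langle\prod_{s=1}^k\frac{F(w_s)}{w_s}\Big\rangle=\sum_{Z}\sum_{(m_i)}\det\Big[\frac{q^{m_i}}{q^{m_i}a_i-a_l}\Big]_{i,l\in Z}\ \prod_{i\in Z}\operatorname*{Res}_{w=a_i}\prod_{n=0}^{m_i-1}F(q^nw),$$
where $Z$ runs over the subsets of $\{0,\dots,N\}$ and $(m_i)_{i\in Z}$ over the families of positive integers with sum $k$.
\end{propo}

\section{An exact formula for the distribution of $r_N(M)$}\label{S3}

\subsection{Statement}

Let $u_i(x)$ be the divided difference of $a\mapsto a^x$ at the nodes $a_0,\dots,a_i$. When all $a_i$ equal one, $u_i(x)=\binom xi$. Let $\hat P(z)=\sum_{x\in\Z}P(x)z^x$ be holomorphic on $\C\setminus\{0\}$, so that $P$ decays faster than any exponential, and assume that $\hat P(a_i)\ne0$ for all $i$. For $\zeta>0$, set
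$$\mathcal D_\zeta(P):=\det\Big[\sum_{x\in\Z}\frac{u_i(x)P(x+l)}{1+\zeta q^x}\Big]_{i,l=0}^N\Big/\det\Big[\sum_{x\in\Z}u_i(x)P(x+l)\Big]_{i,l=0}^N .$$
By Vandermonde's formula, the denominator equals $\pm\prod_ia_i^{-N}\hat P(a_i)\neq0$. In particular, $\mathcal D_\zeta(P)$ is continuous in the $a_i$, and in $\hat P$ for locally uniform convergence.

\begin{theorem}\label{thm:exact}
Let the initial profile be $b$-stationary, with $b=a_0\in I$, and let the trips have biases $a_1,\dots,a_N\in I$. Then for all $\zeta>0$,
$$\E\big[\ee(\zeta q^{r_N(M)})\big]=\mathcal D_\zeta(P),\qquad\text{where}\quad \hat P(z)=\Theta(z)^M(pb/z;p)_\infty .$$
\end{theorem}

We will compute the moments of $q^{r_N(M)}$. They grow too fast to determine its law, so we first truncate the walk in a way that keeps it solvable.

\subsection{A truncated walk and its martingales}

Fix an integer $T\ge1$ and put
$$\Theta_T(w):=\sum_{k\le T}(p^{T-k+1};p)_\infty\,p^{k^2/2}w^k .$$
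By \eqref{euler}, this is a constant multiple of $w^T(-p^{1/2-T}/w;p)_\infty$. Therefore
$$f(w):=\frac{\Theta_T(qw)}{\Theta_T(w)}=\frac{q^{1/2}w}{1+p^{T-1/2}w}.$$

We modify the model in two ways. First, the increments $\eta$ of the initial profile now have generating function $\Theta_T(bw)/\Theta_T(b)$. Thus $\eta\le T$ and
\begin{equation}\label{init}
\E\,q^{k\eta}=\prod_{l=0}^{k-1}f(q^lb).
\end{equation}
Second, when the walk arrives at a site \emph{from the right} during trip $i$, it steps to the right with probability
$$\frac{\gamma(p^{L-r}-p^T)}{1+\gamma p^{L-r}}\quad\text{instead of}\quad\frac{\gamma p^{L-r}}{1+\gamma p^{L-r}},\qquad\text{where }\gamma:=a_ip^{1/2}.$$
Arrivals from the left are treated as before.

An arrival from the left has just decreased $L-r$, so $L-r$ never exceeds $T$. Hence $r_i(j)\le Tj$, and all trips end. Lemma \ref{lem:urn} holds with the same proof and the new probabilities. The first stage, and each stage following an increase of $L$, correspond to arrivals from the right.

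Fix $i,j,n\ge1$, put $\alpha:=\gamma p^T$, and define
$$H_\alpha(X,Y):=\sum_{m=0}^n\qb nm(-\alpha;q)_m(-X)^mY^{n-m}.$$

\begin{lemma}\label{lem:local}
For the truncated walk, let $A=q^{r_{i-1}(j-1)}$, $B=q^{r_i(j-1)}$, $C=q^{r_{i-1}(j)}$ and $D=q^{r_i(j)}$. Then
$$\E\big[H_{q\alpha}(D/\gamma,qB)\,\big|\,\mathcal F_{i,j}\big]=H_\alpha(C/\gamma,A).$$
\end{lemma}

\begin{proof}
In the procedure of Lemma \ref{lem:urn}, put $X=q^L/\gamma$ and $Y=q^r$. The probability of increasing $L$ is $(Y-\alpha X)/(X+Y)$ at an arrival from the right, and $Y/(X+Y)$ at an arrival from the left. We have
\begin{align*}
(X+Y)H_\alpha(X,Y)&=(Y-\alpha X)H_\alpha(qX,Y)+(1+\alpha)XH_{q\alpha}(X,qY),\\
(X+Y)H_{q\alpha}(X,Y)&=YH_\alpha(qX,Y)+XH_{q\alpha}(X,qY).
\end{align*}
Indeed, the coefficients of $Y^{n+1}$ agree. For $1\le m\le n+1$, the coefficient of $(-X)^mY^{n+1-m}$ in the right side minus the left side is
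$$(q^m-1)\qb nm-(q^{n-m+1}-1)\qb n{m-1}=0$$
multiplied by $(-\alpha;q)_m$ in the first line, and by $(-q\alpha;q)_{m-1}$ in the second.

So the process equal to $H_\alpha(X,Y)$ at the start and after each increase of $L$, and to $H_{q\alpha}(X,Y)$ after each increase of $r$, is a martingale. Given $\mathcal F_{i,j}$, the procedure stops after a bounded number of stages. It stops just after an increase of $r$, with $(X,Y)=(D/\gamma,qB)$.
\end{proof}

\subsection{Joint moments}

Call a list of points $(i_s,j_s)_{s\le k}$ \emph{admissible} if $N\ge i_1\ge\dots\ge i_k\ge0$ and $0\le j_1\le\dots\le j_k\le M$. Put
$$g_i(w):=\frac1{w-b}\prod_{l=1}^i\frac{w-pa_l}{w-a_l}.$$

\begin{propo}\label{prop:moments}
For the truncated walk and every admissible list,
$$\E\prod_{s=1}^kq^{r_{i_s}(j_s)}=\Big\langle\prod_{s=1}^kf(w_s)^{j_s}g_{i_s}(w_s)\Big\rangle .$$
\end{propo}

\begin{proof}
Suppose first that each point has $i_s=0$ or $j_s=0$. If $j_1=0$, then as a function of $w_1$ the integrand has all its poles inside $\mathcal C_1$ and is equivalent to $1/w_1$ at infinity. So the first point can be removed from the right side, and also from the left side since $r_{i_1}(0)=0$. After such removals, all $i_s$ vanish. The only pole inside $\mathcal C_k$ is then $w_k=b$, and taking this residue turns each remaining factor $1/(w_s-b)$ into $1/(w_s-qb)$. Iterating gives $\prod_sf(q^{k-s}b)^{j_s}$. By \eqref{init} and the independence of the increments, this is also the left side.

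We proceed by induction on $\sum_s(i_s+j_s)$. Among the points of the list with both coordinates positive, let $(i,j)$ maximize $i+j$. Its copies form a block of $n$ consecutive entries. The points before the block have $j_s\le j-1$, and those after it have $i_s\le i-1$. So the product $W$ of the factors $q^{r_{i_s}(j_s)}$ outside the block is $\mathcal F_{i,j}$-measurable, and Lemma \ref{lem:local} gives
\begin{equation}\label{relation}
\begin{split}
\sum_m\qb nm(-q\alpha;q)_m\,q^{n-m}(-\gamma)^{-m}\,&\E[B^{n-m}D^mW]\\
&=\sum_m\qb nm(-\alpha;q)_m(-\gamma)^{-m}\,\E[A^{n-m}C^mW].
\end{split}
\end{equation}
Each expectation here corresponds to an admissible list, in which the $B$'s precede the $D$'s and the $A$'s precede the $C$'s. The term $\E[D^nW]$ has a nonzero coefficient, and the induction hypothesis applies to all the others. It therefore suffices to show that the integrals satisfy \eqref{relation}.

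Let $v_1,\dots,v_n$ be the integration variables of the block, multiplied by $q/a_i$. With $v=qw/a_i$, we have
$$\frac{f(w)}\gamma=\frac v{1+\alpha v}=:\psi(v),\qquad\frac{g_i(w)}{g_{i-1}(w)}=\frac{1-v}{q-v}.$$
The two sides of \eqref{relation} thus become $\langle\Psi\,\Sigma_1\prod_s\frac{1-v_s}{q-v_s}\rangle$ and $\langle\Psi\,\Sigma_2\rangle$, where $\Psi$ is symmetric in $v_1,\dots,v_n$ and
\begin{align*}
\Sigma_1&=\sum_m\qb nm(-q\alpha;q)_m\,q^{n-m}(-1)^m\prod_{s>n-m}\psi(v_s),\\
\Sigma_2&=\sum_m\qb nm(-\alpha;q)_m(-1)^m\prod_{s>n-m}\psi(v_s).
\end{align*}
We claim that in these integrals, $\Sigma_1$ may be replaced by $\prod_s\frac{q-v_s}{1+\alpha v_s}$ and $\Sigma_2$ by $\prod_s\frac{1-v_s}{1+\alpha v_s}$. The two integrands then coincide, which ends the proof.

By \eqref{vand} with $(y,t)=(-q\alpha,u/q)$ and $(y,t)=(-\alpha,u)$, both replacements are exact at the points $(v_1,\dots,v_n)=(q^{n-1}u,\dots,qu,u)$. After multiplication by $\prod_s(1+\alpha v_s)$, each error is therefore a polynomial of degree at most one in each variable that vanishes at all these points. Such a polynomial is a linear combination of terms of the form $(v_s-qv_{s+1})$ times a monomial in the other variables. Indeed, modulo these terms every square-free monomial of degree $m$ is a multiple of $v_{n-m+1}\cdots v_n$, and these $n+1$ monomials are linearly independent as functions of $u$.

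In each such term, the factor $v_s-qv_{s+1}$ cancels the corresponding denominator in $\langle\cdot\rangle$. The contour of $v_s$ can then be shrunk to that of $v_{s+1}$ without crossing a pole. The integrand is antisymmetric in these two variables, so the integral vanishes.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exact}}

Let $G$ be holomorphic on $\C\setminus\{0\}$, and let $\omega=(\omega_l)$ be a finite family of distinct simple positive zeros of $G$. Define $\phi_l$ and $\Delta_\zeta$ by
$$\sum_{x\in\Z}\phi_l(x)z^{x-1}=\frac{G(z)}{(z-\omega_l)G'(\omega_l)},\qquad\Delta_\zeta(G,\omega):=\det\Big[\sum_{x\in\Z}\frac{\omega_i^{x-1}\phi_l(x)}{1+\zeta q^x}\Big]_{i,l}.$$
Evaluating the first formula at $z=\omega_i$ gives
\begin{equation}\label{biorth}
\sum_x\omega_i^{x-1}\phi_l(x)=\delta_{il}.
\end{equation}
If $a=(a_0,\dots,a_N)$ has distinct entries, we have
\begin{equation}\label{DeltaD}
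\Delta_\zeta(G,a)=\mathcal D_\zeta(P)\qquad\text{for}\quad G(z)=\hat P(z)\prod_{i=0}^N(1-a_i/z).
\end{equation}
Indeed, the $\phi_l$ then span the same space as $P(\cdot),\dots,P(\cdot+N)$, and the functions $a_i^{x-1}$ span the same space as the $u_i$. The ratio defining $\mathcal D_\zeta$ does not depend on the choice of the two bases, and \eqref{biorth} identifies it with $\Delta_\zeta$.

Assume for now that the $a_i$ are distinct, and consider the truncated walk. Put
$$G(z):=\Theta_T(z)^M(b/z;p)_\infty\prod_{i=1}^N(1-a_i/z),$$
so that $F(w):=wf(w)^Mg_N(w)$ equals $G(qw)/G(w)$. Propositions \ref{prop:moments} and \ref{prop:unnest} give
\begin{equation}\label{momdet}
\frac{\E\,q^{kr_N(M)}}{(p;p)_k}=\sum_Z\sum_{(m_i)}\det\Big[\frac{q^{m_i}G(q^{m_i}a_i)}{(q^{m_i}a_i-a_l)G'(a_l)}\Big]_{i,l\in Z}.
\end{equation}
The Laurent series of $G$ has no power of $z$ above $TM$, so $\phi_l(x)=0$ for $x>TM$. For $|\zeta|<p^{TM}$ we may thus expand $1/(1+\zeta q^x)$, and the $(i,l)$ entry of $\Delta_\zeta(G,a)$ becomes
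$$\delta_{il}+\sum_{m\ge1}(-\zeta)^m\frac{q^mG(q^ma_i)}{(q^ma_i-a_l)G'(a_l)}.$$
Expanding in principal minors, the coefficient of $(-\zeta)^k$ in $\Delta_\zeta(G,a)$ is \eqref{momdet}. Since $r_N(M)\le TM$, \eqref{euler} shows that
$$\E\big[\ee(\zeta q^{r_N(M)})\big]=\Delta_\zeta(G,a)$$
for small $\zeta$. Both sides are analytic off the negative axis, so this holds for all $\zeta>0$. By \eqref{DeltaD}, we have proved the theorem for the truncated walk, with $\Theta_T$ in place of $\Theta$.

Let now $T\to\infty$. Then $\Theta_T\to\Theta$ locally uniformly on $\C\setminus\{0\}$. The probability of each initial profile and each finite sequence of $N$ trips converges to its value for the original walk. These values sum to one, so the law of $r_N(M)$ converges. The same argument shows that this law is continuous in $a_0,\dots,a_N$, which removes the assumption that they are distinct. \qed

\section{Fluctuations in the stationary case}\label{S4}

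From now on, the trips are unbiased.

\subsection{Statement}

Put $d_k:=p^{k+1/2}$ and, for $w\ge1$,
$$\chi(w):=\sum_{k\in\Z}d_k\Big(\frac{w-1}{1+d_kw}\Big)^2 .$$
Each term has a positive derivative on $(1,\infty)$ and tends to $1/d_k$ at infinity. So $\chi$ increases from $0$ to $\infty$, and for $\tau>0$ there is a unique $\rho=\rho(\tau)>1$ with $\chi(\rho)=\tau$. Define
$$\mu(\tau):=\frac{\rho\Theta'(\rho)}{\Theta(\rho)}+\frac\tau{\rho-1},\qquad\sigma(\tau):=\Big(\frac{\rho^2\chi'(\rho)}{2(\rho-1)^2}\Big)^{1/3}.$$

\begin{theorem}\label{thm:stat}
Let $M\to\infty$ and $N/M\to\tau\in(0,\infty)$. If the initial profile is $b$-stationary with $1\le b<\min(\rho(\tau),q^{1/2})$, then for all real $y$,
$$\PP\big(r_N(M)\le M\mu(N/M)+y\,\sigma(\tau)M^{1/3}\big)\longrightarrow F_2(y).$$
\end{theorem}

The constants come from the function
$$S(w):=\log\Theta(w)+\tau\log(1-1/w)-\mu(\tau)\log w .$$
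With $\partial:=w\,d/dw$, formula \eqref{jacobi} gives
\begin{equation}\label{S2der}
\partial^2S(w)=\sum_{k\in\Z}\frac{d_kw}{(1+d_kw)^2}-\frac{\tau w}{(w-1)^2}=\frac{w\,(\chi(w)-\tau)}{(w-1)^2}.
\end{equation}
Hence $\partial S(\rho)=\partial^2S(\rho)=0$ and $\partial^3S(\rho)=2\sigma^3$. Also, $\partial S$ is minimal on $(1,\infty)$ at $\rho$, which gives the formula for $\mu$ in the introduction. As a minimum of affine functions, $\mu$ is concave and thus locally Lipschitz.

\subsection{Comparison with a determinantal process}

The sequence $P$ of Theorem \ref{thm:exact} is not the law of a random variable, so $\mathcal D_\zeta(P)$ is an average under a signed measure (compare \cite{IS}). We recover positivity by adding particles. For $J\ge0$, let
$$Q_J(z):=\prod_{l=0}^J(1-bp^l/z),\qquad G_J(z):=\Theta(z)^M(1-1/z)^NQ_J(z),$$
and for $x,x'\in\Z$, let
\begin{equation}\label{kernel}
K_J(x,x'):=\frac1{(2\pi\ii)^2}\oint dw\oint dz\ \frac{G_J(z)}{G_J(w)}\,\frac{w^{x'-1}z^{-x}}{z-w}.
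\end{equation}
The $w$-contour lies in the right half-plane and surrounds all positive zeros of $G_J$. The $z$-contour is a circle centred at $0$ that surrounds the $w$-contour.

\begin{lemma}\label{lem:det}
There is a determinantal point process $\xi^J$ on $\Z$ with kernel $K_J$ and $N+J+1$ points, and for all $\zeta>0$,
$$\E\big[\ee(\zeta q^{r_N(M)})\big]=\lim_{J\to\infty}\E\prod_{x\in\xi^J}\frac1{1+\zeta q^x}.$$
\end{lemma}

\begin{proof}
First replace $(1-1/z)^N$ by $\prod_{i=1}^N(1-a_i/z)$, where $a_1,\dots,a_N\in I\setminus\{b\}$ are distinct. The positive zeros $\omega_1>\dots>\omega_n$ of $G_J$, with $n=N+J+1$, are then simple, and $K_J(x,x')=\sum_l\phi_l(x)\omega_l^{x'-1}$. Give the configuration $x_1>\dots>x_n$ the weight
$$\det[K_J(x_i,x_j)]=\det[\phi_l(x_j)]\,\det[\omega_l^{x_j-1}].$$
These weights sum to one, by \eqref{biorth} and the Cauchy--Binet formula.

They also have a constant sign. The last determinant is a generalized Vandermonde determinant, and it is positive. If $\Pi(x)$ is the coefficient of $z^x$ in $\Theta(z)^M$, the $\phi_l$ span the same space as $\Pi(\cdot),\dots,\Pi(\cdot+n-1)$. So $\det[\phi_l(x_j)]$ is a constant times $\det[\Pi(x_j+l-1)]$, which is a minor of the Toeplitz matrix of $\Pi$. By \eqref{jacobi}, this matrix is a limit of products of bidiagonal matrices with nonnegative entries, so its minors are nonnegative.

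The weights thus define a probability measure, a two-sided version of the Schur measure \cite{Oko}. It is a biorthogonal ensemble, hence determinantal with kernel $K_J$ \cite{Bor99}. By the Cauchy--Binet formula again,
$$\E\prod_{x\in\xi^J}\frac1{1+\zeta q^x}=\Delta_\zeta(G_J,\omega).$$
Now observe that
$$\frac{(bp^l)^{x-1}+\zeta q\,(bp^{l-1})^{x-1}}{1+\zeta q^x}=(bp^l)^{x-1}.$$
For $l=J,\dots,1$ in turn, add $\zeta q$ times the row of the zero $bp^{l-1}$ to the row of the zero $bp^l$. By \eqref{biorth}, these $J$ rows become rows of the identity matrix. What remains is $\Delta_\zeta(G_J,a)$, so that by \eqref{DeltaD},
\begin{equation}\label{finiteJ}
\E\prod_{x\in\xi^J}\frac1{1+\zeta q^x}=\mathcal D_\zeta(P_J),\qquad\hat P_J(z):=\Theta(z)^M\prod_{l=1}^J(1-bp^l/z).
\end{equation}

Next let $a_1,\dots,a_N\to1$. The kernel converges pointwise. In \eqref{kernel}, the $z$-circle may be taken arbitrarily large or arbitrarily small, since the residue at $z=w$ is holomorphic inside the $w$-contour. Hence $|K_J(x,x')|\le C_RR^{-|x|}C^{|x'|}$ for every $R$, uniformly in the $a_i$. By dominated convergence, the limiting weights sum to one. They define $\xi^J$, and the correlation functions and \eqref{finiteJ} pass to the limit. Finally $\mathcal D_\zeta(P_J)\to\mathcal D_\zeta(P)$ as $J\to\infty$, and Theorem \ref{thm:exact} concludes.
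\end{proof}

\subsection{Choice of the contours}

\begin{lemma}\label{lem:contours}
\begin{enumerate}
\item For $R\ge\rho$ and $0<|\theta|\le\pi$,
$$\Re S(Re^{\ii\theta})<S(R)-(1-\cos\theta)\,\partial^2S(R).$$
\item There is a path $\Gamma$ that starts at $0$ and then stays in $\{\Re u<0,\ 0<\Im u<\pi\}$, along which, for some $c>0$,
$$\Re S(\rho e^u)-S(\rho)\ge c\min(|u|^2,|u|^3).$$
It consists of finitely many segments, the first in the direction $e^{2\pi\ii/3}$, followed by a half-line of $\{\Im u=\pi/2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z=Re^{\ii\theta}$ with $0<\theta<\pi$, \eqref{jacobi} and \eqref{S2der} give
$$-\frac d{d\theta}\Re S(z)=\sin\theta\,\Big(\sum_{k\in\Z}\frac{d_kR}{|1+d_kz|^2}-\frac{\tau R}{|z-1|^2}\Big)>\sin\theta\ \partial^2S(R).$$
Integrating in $\theta$ proves the first statement.

For the second, note that $\Theta(p^nw)=q^{n^2/2}w^{-n}\Theta(w)$, and that $\Theta$ has no zero on the unit circle or with $\Re w\ge0$. Consequently
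\begin{equation}\label{growth}
\Re S(w)\ge c\,(\log|w|)^2
\end{equation}
for all small $w\ne0$ that satisfy $\Re w\ge0$ or lie on one of the circles $|w|=p^n$.

Since $S(\rho e^u)-S(\rho)=\sigma^3u^3/3+O(u^4)$, the open set
$$\mathcal O:=\{w:\ 0<|w|<\rho,\ \Re S(w)>S(\rho)\}$$
contains $\rho\exp(se^{2\pi\ii/3})$ for small $s>0$. Let $\Omega$ be its connected component containing these points. The function $\Re S$ is subharmonic on $\C\setminus\{0\}$, and by the first statement it is at most $S(\rho)$ on the boundary of $\Omega$ away from $0$. The maximum principle forces $0$ to be in the closure of $\Omega$.

So for large $n$, $\Omega$ meets the circle $|w|=p^n$. By \eqref{growth} it contains this circle, as well as the segment $(0,\ii p^n]$. Join the initial arc to $\ii p^n$ by a path in $\Omega$. As $\mathcal O$ is open and symmetric under conjugation, we can fold this path into the upper half-plane, push it off the real axis, and make it polygonal in $u=\log(w/\rho)$. Continue it along the imaginary axis to $w=0$. The stated bound follows from the Taylor expansion near $u=0$, from \eqref{growth} near infinity, and from compactness in between.
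\end{proof}

\subsection{Proof of Theorem \ref{thm:stat}}

In this proof, $\rho$, $\mu$ and $S$ are those associated with $N/M$ rather than $\tau$, and $\lambda:=\sigma(\tau)M^{1/3}$. We keep the path $\Gamma$ associated with $\tau$. For large $M$, we have $b<\rho$, and the bound along $\Gamma$ holds with a smaller constant, since the Taylor expansion and \eqref{growth} are locally uniform in $\tau$. Let $J=J(M)$ be arbitrary. No constant below depends on $J$ or $M$.

In \eqref{kernel}, take $z=\rho e^{s/\lambda}$ with $\Re s=1$ and $|\Im s|\le\pi\lambda$. Take $w=\rho e^{t/\lambda}$, with $t$ running over $\lambda\Gamma$ and its conjugate. This $w$-contour meets the real axis only at $0$ and $\rho$. It winds once around the points of $(0,\rho)$, and not around the other real points. It is allowed because all zeros of $G_J$ are real and, by \eqref{growth}, the integrand vanishes faster than any power as $w\to0$ with $\Re w\ge0$. For $x=M\mu+\lambda X$ and $x'=M\mu+\lambda X'$, we get
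$$\lambda\rho^{x-x'}K_J(x,x')=\frac1{(2\pi\ii)^2}\iint e^{M(S(z)-S(w))}\,\frac{Q_J(z)}{Q_J(w)}\,\frac{e^{X't-Xs}}{\lambda(1-w/z)}\,ds\,dt .$$

We bound the factors in turn.
\begin{itemize}
\item With $R=\rho e^{1/\lambda}$, we have $S(R)-S(\rho)=O(\lambda^{-3})$ and $\partial^2S(R)\ge c/\lambda$. Lemma \ref{lem:contours} then gives $|e^{M(S(z)-S(w))}|\le Ce^{-c|s|^2-c|t|^2}$.
\item $Q_J(z)$ is bounded. So is $1/Q_J(w)$: away from $w=0$ the contour avoids the points $bp^l$, and on the imaginary axis each factor of $Q_J$ has modulus at least one.
\item $\lambda|1-w/z|\ge\lambda(1-e^{-1/\lambda})\ge1/2$.
\item If $X'\ge y$, then $|e^{X't-Xs}|\le e^{-X}e^{|y||t|}$, because $\Re t\le0$.
\end{itemize}
Moreover $|t|$ is comparable to the arclength along $\lambda\Gamma$. So $|\lambda\rho^{x-x'}K_J(x,x')|\le C_ye^{-X}$ for $X,X'\ge y$. By dominated convergence, the left side of the formula above converges, locally uniformly in $X$ and $X'$, to
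$$\frac1{(2\pi\ii)^2}\int_{e^{-2\pi\ii/3}\infty}^{e^{2\pi\ii/3}\infty}dt\int_{1-\ii\infty}^{1+\ii\infty}ds\ \frac{e^{s^3/3-Xs-t^3/3+X't}}{s-t},$$
which is the Airy kernel. Recall that $F_2(y)$ is its Fredholm determinant on $(y,\infty)$. Let $\xi_1:=\max\xi^J$. The factor $\rho^{x-x'}$ does not affect determinants, and Hadamard's inequality lets us pass to the limit in each term of the Fredholm series. Thus
\begin{equation}\label{edge}
\PP(\xi_1\le M\mu+\lambda y)=\sum_{n\ge0}\frac{(-1)^n}{n!}\sum_{x_1,\dots,x_n>M\mu+\lambda y}\det[K_J(x_i,x_j)]\longrightarrow F_2(y).
\end{equation}

To conclude we use an elementary fact. Suppose that $h$ decreases from $1$ to $0$ on the real line, that $\lambda\to\infty$, and that $F$ is a continuous distribution function. Then $Y/\lambda$ converges in law to $F$ if and only if $\E\,h(Y-\lambda y)\to F(y)$ for all $y$. Indeed, up to a uniformly small error, $h(Y-\lambda y)$ lies between the indicators of $Y/\lambda\le y-\varepsilon$ and $Y/\lambda\le y+\varepsilon$.

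Take $\zeta=q^{-M\mu-\lambda y}$. The points of $\xi^J$ are distinct integers, so
$$\ee(\zeta q^{\xi_1})\le\prod_{x\in\xi^J}\frac1{1+\zeta q^x}\le\frac1{1+\zeta q^{\xi_1}}.$$
By \eqref{edge}, the expectations of both bounds tend to $F_2(y)$. Choosing $J(M)$ large enough in Lemma \ref{lem:det}, we obtain $\E[\ee(\zeta q^{r_N(M)})]\to F_2(y)$ for every $y$. The elementary fact, with $h(x)=\ee(q^x)$, gives the theorem. \qed

\subsection{A fixed number of trips}

The exact formula also covers the regime of the TSRM. Let $v$ be the variance of $\pi_1$.

\begin{propo}\label{prop:GUE}
Let $N$ be fixed and the initial profile be $1$-stationary. As $M\to\infty$, $r_N(M)/\sqrt{vM}$ converges in law to the largest eigenvalue of an $(N+1)\times(N+1)$ GUE matrix, normalized so that the eigenvalue density is proportional to $\prod_{i<j}(y_i-y_j)^2e^{-\sum y_i^2/2}$.
\end{propo}

\begin{proof}
Put $\lambda=\sqrt{vM}$, and let $\varphi$ be the standard Gaussian density. In $\mathcal D_\zeta(P)$ we may replace $P(x+l)$ by the $l$-th forward difference $\nabla^lP(x)$, which has generating function $(1/z-1)^l\hat P(z)$. By \eqref{jacobi}, $|\Theta(Re^{\ii\theta})|\le\Theta(R)e^{-c\theta^2}$ for $|\theta|\le\pi$ and $R$ close to $1$. Cauchy's formula on the circles $|z|=e^{\pm1/\lambda}$ then gives
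$$\lambda^{l+1}\nabla^lP(x)/\hat P(1)=\varphi^{(l)}(x/\lambda)+o(1),$$
and bounds the left side by $Ce^{-|x|/\lambda}$. With $\zeta=q^{-\lambda y}$, we obtain
$$\E\big[\ee(\zeta q^{r_N(M)})\big]\longrightarrow\det\Big[\int_{-\infty}^yt^i\varphi^{(l)}(t)\,dt\Big]_{i,l=0}^N\Big/\det\Big[\int_{-\infty}^\infty t^i\varphi^{(l)}(t)\,dt\Big]_{i,l=0}^N .$$
Since $\varphi^{(l)}/\varphi$ is a polynomial of degree $l$, Andr\'eief's identity shows that this is the distribution function of the largest eigenvalue. We conclude as in the previous proof.
\end{proof}

\section{Flat initial condition}\label{S5}

\subsection{Statement}

We now come to the result announced in the introduction. It holds for any initial profile that is small on the scale of the fluctuations.

\begin{theorem}\label{thm:flat}
Let $\beta>0$, and let $M\to\infty$ with $N/M\to\tau\in(0,\infty)$. Suppose that the initial profile is flat or, more generally, deterministic with $h:=\max_j|r_0(j)|=o(M^{1/3})$. Then for all real $y$,
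$$\PP\big(R_{N,M}\le M\mu(N/M)+y\,\sigma(\tau)M^{1/3}\big)\longrightarrow F_2(y).$$
\end{theorem}

We have no exact formula in this case. Instead, we trap $r_N(M)$ between two copies of the stationary model.

\subsection{Exponential clocks}

We use Rubin's construction \cite{Davis}. Attach to each site $j\ge1$ its own independent standard exponential variables $(E_k)_{k\in\Z}$, $(E'_k)_{k\in\Z}$ and $(E''_i)_{i\ge0}$. Omitting the index $j$, set
$$U(r):=\sum_{k<r}E_kq^k,\qquad V(L):=\sum_{k<L}E'_kq^{k+1/2},\qquad\Phi(t):=\max\{L:V(L)\le t\}.$$
The odds \eqref{odds} are those of a race between a clock of rate $p^{L+1/2}$ for right steps and a clock of rate $p^r$ for left steps. Use $E'_L$ for the former. For the latter, use $E_r$ if the left step is followed by a return, and $E''_i$ if it is the last one of trip $i$. By Lemma \ref{lem:urn} and the lack of memory of the clocks, the array $(r_i(j))$ can be built by induction on $j$ as follows: with $x_i:=r_i(j-1)$,
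\begin{equation}\label{clock}
r_i(j)=\Phi\Big(V(r_0(j))+U(x_i)-U(x_0)+\sum_{l=1}^iE''_lq^{x_l}\Big),\qquad i\ge1 .
\end{equation}

The stationary model has a similar description, in which the clocks run from level $-\infty$. For $b\in[1,q^{1/2})$, start from a constant integer column $r^b_i(0)$. With $x_i:=r^b_i(j-1)$, define
\begin{equation}\label{clockb}
r^b_i(j):=\Phi\Big(U(x_i)+\sum_{l=0}^iE''_lq^{x_l}+(b-1)\big(U(x_0)+E''_0q^{x_0}\big)\Big),\qquad i\ge0 .
\end{equation}

\begin{lemma}\label{lem:clock}
The array $(r^b_i(j)-r^b_0(0))$ has the law of $(r_i(j))$ for the $b$-stationary initial profile.
\end{lemma}

\begin{proof}
Condition on the column $(x_i)$ and on the earlier columns. Then $r_0^b(j)=\Phi(t_0)$ with $t_0=b(U(x_0)+E''_0q^{x_0})$. The argument of $\Phi$ in \eqref{clockb} is $t_0+U(x_i)-U(x_0)+\sum_{l=1}^iE''_lq^{x_l}$, and the terms added to $t_0$ are independent of it. By lack of memory, given $r_0^b(j)$, the rest of the column has the law \eqref{clock}. It remains to show that $\Phi(t_0)-x_0$ has law $\pi_b$.

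This variable is distributed as $\eta_{x_0}$, where $\eta_x:=\Phi(bU(x+1))-x$. The sequence $(\eta_x)_{x\in\Z}$ is stationary, by scaling. It is also an irreducible Markov chain. One transition consists of a step down, followed by steps up until the first failure, the odds of success at level $k$ being $bp^{k+1/2}=\pi_b(k+1)/\pi_b(k)$. Start a transition from $\pi_b$, and let $\nu(k)$ be the probability that an attempt is made at level $k$. Then
$$\nu(k)=\pi_b(k+1)+\nu(k-1)\,\frac{\pi_b(k)}{\pi_b(k-1)+\pi_b(k)}.$$
The only solution vanishing at $-\infty$ is $\nu(k)=\pi_b(k)+\pi_b(k+1)$, so the transition ends at $k$ with probability $\pi_b(k)$. Hence $\pi_b$ is the unique invariant law, and it is the law of $\eta_x$.
\end{proof}

The functions $U$ and $\Phi$ are nondecreasing, which will give both comparisons. Put $m:=\lceil(\log M)^2\rceil$.

\subsection{Upper bound}

Fix $b$ with $1<b<\min(\rho(\tau),q^{1/2})$. Build $r^b$ with the same clocks as $r$, starting from $r^b_i(0)=h+2m$. The random walk $j\mapsto r_0^b(j)$ has a positive drift, so with probability tending to one it stays above $h+m$. Moreover, at any given site,
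$$\PP\big(V(h)>E''_0q^{h+m}\big)\le p^m\,\E V(0).$$
Since $Mp^m\to0$, with probability tending to one we have
$$V(r_0(j))\le E''_0\,q^{r^b_0(j-1)}\qquad\text{at every site }j\le M .$$
On this event, if $r_i(j-1)\le r_i^b(j-1)$ for all $i\ge1$, then the argument of $\Phi$ in \eqref{clock} is at most that in \eqref{clockb}. By induction on $j$, we get $r_N(M)\le r^b_N(M)$.

\subsection{Lower bound}

This time the first $m$ trips serve as a buffer. Build $r^1$ by \eqref{clockb} with $b=1$, starting from $r^1_i(0)=-h$, and with $E''_l$ replaced by $E''_{l+m+1}$. Consider the event that
$$\sum_{l=1}^mE''_l\,q^{r_0(j-1)}\ge U(r_0(j-1))\qquad\text{at every site }j\le M .$$
By scaling and the exponential Markov inequality, it fails with probability at most
$$M\,2^{-m}\,\E\,e^{U(0)}=M\,2^{-m}/(p;p)_\infty\longrightarrow0 .$$
On this event, since $x_l\ge x_0$, the argument of $\Phi$ in \eqref{clock} for the trip $i+m+1$ is at least
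$$U(x_{i+m+1})+\sum_{l=0}^iE''_{l+m+1}\,q^{x_{l+m+1}}.$$
By induction on $j$, we get $r_{i+m+1}(j)\ge r^1_i(j)$ for all $i\ge0$.

Altogether, with probability tending to one,
$$r^1_{N-m-1}(M)\le r_N(M)\le r_N^b(M).$$
By Lemma \ref{lem:clock}, Theorem \ref{thm:stat} applies to both bounds, up to shifts of order $h+m$. The two centerings differ by $O(m)$ because $\mu$ is locally Lipschitz, and $|R_{N,M}-r_N(M)|\le h$. All these errors are $o(M^{1/3})$, which proves Theorem \ref{thm:flat}. \qed

\end{document}
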